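\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathrm{ZZ}}
\newcommand{\FZZ}{\mathrm{FZZ}}
\newcommand{\IG}{\mathrm{IG}}
\newcommand{\hM}{\widehat M}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\title{FZZ and ZZ formulas of boundary Liouville CFT for all $\gamma\in(0,2]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The bulk one-point function of Liouville conformal field theory on the disk is predicted to be given by the FZZ formula when the boundary values are free, and by the ZZ formula when they are infinite. Ang, Remy and Sun proved the FZZ formula for $\gamma<2$. We prove both formulas for every $\gamma\in(0,2]$. For free boundary values we reach the critical coupling and find the area law for every insertion $\alpha<Q$: it is an inverse gamma law, whose shape freezes at $\alpha=\gamma/2$. For infinite boundary values we construct all bulk correlation functions as limits of Dirichlet ones, and confirm the prediction of Zamolodchikov and Zamolodchikov (2001) on the whole range $\alpha<Q$. This second proof rests on correlation inequalities, a BPZ equation that holds only in the limit, and log-concavity in $\alpha$.
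\end{abstract}

\section{Introduction}

Liouville conformal field theory (LCFT) is the theory of a random conformal factor with an exponential interaction. It was constructed from the Gaussian free field (GFF) on the sphere in \cite{DKRV} and on the disk in \cite{HRV}. On the sphere its structure constant is given by the DOZZ formula, proved in \cite{KRV20}. On a surface with boundary one must also choose a boundary condition, and the first quantity to compute is the bulk one-point function on the disk.

Physics offers two kinds of conformal boundary condition. In the first, the field is free on the boundary. The one-point function is then given by the formula of Fateev, Zamolodchikov and Zamolodchikov (FZZ) \cite{FZZ}, which Ang, Remy and Sun \cite{ARS} proved for $\gamma\in(0,2)$. For these $\gamma$ the other structure constants were derived in \cite{ARSZ}, and the conformal bootstrap was carried out in \cite{GRW}. In the second, the field is $+\infty$ on the boundary, so that the disk becomes a quantum hyperbolic plane. Zamolodchikov and Zamolodchikov (ZZ) \cite{ZZ} predicted the one-point function, and this case is raised as a future direction in \cite[Section 1.4.3]{ARS}. To our knowledge it has had no probabilistic construction.

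In this paper we compute the one-point function for both boundary conditions and all $\gamma\in(0,2]$. We state the results in Section~\ref{sec:results}, outline the proofs in Section~\ref{sec:strategy}, and discuss consequences and remaining questions in Sections~\ref{sec:gmc} and~\ref{sec:outlook}.

\subsection{Boundary Liouville CFT and the FZZ and ZZ formulas}\label{sec:results}

Fix $\gamma\in(0,2]$ and set $b=\frac\gamma2$, $Q=b+\frac1b$ and $\Delta_\alpha=\frac\alpha2(Q-\frac\alpha2)$. On the unit disk $\D$, let $X$ be the Dirichlet GFF and $h$ the free boundary GFF with mean zero on $\partial\D$. Their covariances are
\[
G(x,y)=\log\Big|\frac{1-x\bar y}{x-y}\Big|\qquad\text{and}\qquad -\log|x-y|-\log|1-x\bar y|.
\]
For $\phi\in\{X,h\}$ let $\phi_\eps$ denote the circle average. For $\gamma<2$ define the area measure and the boundary length by
\begin{equation}\label{eq:meas}
\cA_\phi=\varkappa\lim_{\eps\to0}\eps^{\gamma^2/2}e^{\gamma\phi_\eps}d^2x,\qquad
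L=\frac{\Gamma(1-b^2)}{\pi}\lim_{\eps\to0}\int_{\partial\D}\eps^{\gamma^2/4}e^{bh_\eps}|dx|,\qquad
\varkappa=\frac{\Gamma(1-b^2)}{\pi\Gamma(b^2)}.
\end{equation}
The prefactors only rescale the cosmological constants. They are chosen so that $\cA_\phi$ and $L$ have limits as $\gamma\uparrow2$. These limits are the critical objects
\begin{equation}\label{eq:crit}
\cA_\phi=\frac2\pi\lim_{\eps\to0}\big(2\log\tfrac1\eps-\phi_\eps\big)\eps^2e^{2\phi_\eps}d^2x,\qquad
L=\frac1\pi\lim_{\eps\to0}\int_{\partial\D}\big(2\log\tfrac1\eps-h_\eps\big)\eps e^{h_\eps}|dx|,
\end{equation}
which we use when $\gamma=2$.

\medskip\noindent\textbf{Free boundary values.} For $\alpha<Q$ put $A_\alpha=\int_\D|x|^{-\gamma\alpha}d\cA_h$ and $p=\frac2\gamma(Q-\alpha)$. Following \cite{ARS}, the one-point function at the origin is
\begin{equation}\label{eq:U}
U(\alpha)=\int_\R e^{(\alpha-Q)c}\,\E\big[e^{-\mu e^{\gamma c}A_\alpha-\mu_Be^{bc}L}-1\big]\,dc .
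\end{equation}
The FZZ prediction reads
\begin{equation}\label{eq:FZZ}
U_\FZZ(\alpha)=\frac4\gamma\,\mu^{p/2}\,\Gamma(1-pb^2)\,\Gamma(-p)\cos(p\theta),\qquad \cos\theta=\frac{\mu_B}{\sqrt\mu},\quad \operatorname{Re}\theta\in[0,\pi].
\end{equation}
For $s<4/\gamma^2$ let $\P_s$ be the probability measure proportional to $L^s\,\P$. The substitution $\ell=e^{bc}L$ in \eqref{eq:U} shows that conditioning the Liouville field on its boundary length produces $\P_p$. Adding a factor $e^{b(p-s)c}$ to the zero mode integral produces $\P_s$ instead. We write $\IG(p)$ for the inverse gamma law with shape $p$ and scale $\frac14$.

\begin{theorem}\label{thm:FZZ}
Let $\gamma\in(0,2]$ and $\alpha<Q$.
\begin{enumerate}
\item[(i)] If $\alpha>\frac\gamma2$, then $A_\alpha/L^2$ has law $\IG(p)$ under $\P_p$.
\item[(ii)] If $\alpha\le\frac\gamma2$, then $\E[L^p]=\infty$, and the law of $A_\alpha/L^2$ under $\P_s$ converges to $\IG(4/\gamma^2)$ as $s\uparrow4/\gamma^2$.
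\item[(iii)] If $\alpha>\frac2\gamma$, $\mu>0$ and $\mu_B\in\mathbb C$, then \eqref{eq:U} converges absolutely if and only if $\operatorname{Re}\mu_B\ge-\sqrt\mu$. In that case $U(\alpha)=U_\FZZ(\alpha)$.
\end{enumerate}
\end{theorem}

For $\gamma<2$, part (i) and the case $\mu_B>0$ of (iii) are Theorems 1.2 and 1.1 of \cite{ARS}. We take them as input, and the larger range of $\mu_B$ is an easy consequence. The case $\gamma=2$ and part (ii) are what we add. The closest results at criticality are the law of $L$ \cite{Remy,APS} and the Brownian encoding of the critical quantum disk \cite{AHPS}, neither of which involves the area in the presence of a bulk insertion.

\medskip\noindent\textbf{Infinite boundary values.} Write $M=\cA_X$ and $G_z=G(z,\cdot)$. Fix $\mu>0$ and set
\[
Z(g)=\E\Big[\exp\Big(-\mu\int_\D e^{\gamma g}\,dM\Big)\Big].
\]
Given a bounded harmonic function $f$, the Liouville field with boundary values $f$ is $\phi=X+f$ under the probability measure proportional to $e^{-\mu\int e^{\gamma f}dM}\,\P$. Girsanov's theorem gives the correlation functions of the fields $V_\alpha(z)=\lim\eps^{\alpha^2/2}e^{\alpha\phi_\eps(z)}$. For distinct $z_j\in\D$ and $\alpha_j<Q$ they are
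\begin{equation}\label{eq:corr}
\Big\langle\prod_jV_{\alpha_j}(z_j)\Big\rangle_f
=\prod_je^{\alpha_jf(z_j)}(1-|z_j|^2)^{\alpha_j^2/2}\prod_{j<k}e^{\alpha_j\alpha_kG(z_j,z_k)}\;
\frac{Z(f+\sum_j\alpha_jG_{z_j})}{Z(f)},
\end{equation}
and we take this as the definition. In our normalization the ZZ prediction \cite[(2.16)]{ZZ} is
\begin{equation}\label{eq:ZZ}
U_\ZZ(\alpha)=\mu^{-\alpha/\gamma}\,\frac{\Gamma(bQ)\,\Gamma(1+Q/b)}{\Gamma\big(b(Q-\alpha)\big)\,\Gamma\big(1+(Q-\alpha)/b\big)} .
\end{equation}

\begin{theorem}\label{thm:ZZ}
Let $\gamma\in(0,2]$ and $\mu>0$, and let $f_n$ be bounded harmonic functions with $\inf_\D f_n\to+\infty$. For all distinct $z_j\in\D$ and all $\alpha_j<Q$, the limit
\[
\Big\langle\prod_jV_{\alpha_j}(z_j)\Big\rangle_\ZZ=\lim_{n\to\infty}\Big\langle\prod_jV_{\alpha_j}(z_j)\Big\rangle_{f_n}
\]
exists in $(0,\infty)$ and does not depend on the sequence. It is covariant under M\"obius maps of $\D$, with weights $(\Delta_{\alpha_j},\Delta_{\alpha_j})$. For every $\alpha<Q$,
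\[
\langle V_\alpha(z)\rangle_\ZZ=\frac{U_\ZZ(\alpha)}{(1-|z|^2)^{2\Delta_\alpha}} .
\]
\end{theorem}

The two formulas are related as follows (see \cite{Martinec}). The reflection formula for $\Gamma$ gives
\[
U_\FZZ(\alpha)\big|_{\theta=\pi(1+b^2)}-U_\FZZ(\alpha)\big|_{\theta=\pi(1-b^2)}=\frac{4\pi^2}{b}\,\frac{\mu^{p/2}}{\Gamma(pb^2)\Gamma(1+p)},
\]
which is $U_\ZZ(\alpha)$ up to a factor independent of $\alpha$. The two values of $\theta$ give the same $\mu_B$, and the first is reached by continuing around the threshold $\mu_B=-\sqrt\mu$. Thus Theorem~\ref{thm:ZZ} gives a probabilistic meaning, for all $\alpha<Q$, to the jump of the FZZ formula between these two sheets.

\subsection{A proof strategy based on correlation inequalities}\label{sec:strategy}

For Theorem~\ref{thm:FZZ}, the local convergence of the measures as $\gamma\uparrow2$ is known \cite{APS,Powell}. What is needed is that no area escapes to the boundary or to the insertion. We obtain this by comparison with a branching random walk kept below a barrier.

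The proof of Theorem~\ref{thm:ZZ} does not use conformal welding or the results of \cite{ARS}. It has three steps.
\begin{itemize}
\item \emph{Monotonicity.} The one-point function is monotone in the boundary values. This comes from the FKG inequality on a lattice, a method that goes back to \cite{GRS}; see \cite{AHK} for exponential interactions. Together with the equation of motion, monotonicity yields bounds that are uniform in the boundary values. They are a quantum version of the Ahlfors--Schwarz lemma \cite{Ahlfors}.
\item \emph{An approximate BPZ equation.} Dirichlet boundary values are not conformally invariant, so the BPZ equation for $\langle V_\alpha(0)V_{-b}(z)\rangle_f$ fails. We show that the defect is exactly a derivative with respect to $f$. By monotonicity it vanishes in the limit.
\item \emph{Log-concavity.} The limiting equation gives a relation between the values at $\alpha$ and $\alpha-b$. Such a relation is usually paired with a dual one, with step $1/b$. We replace the dual relation by log-concavity in $\alpha$, and conclude as in the Bohr--Mollerup theorem.
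\end{itemize}

The use of a degenerate insertion is due to Teschner \cite{Teschner}, and was made rigorous in \cite{KRV19,KRV20,Remy}. The limiting two-point function and its factorization at large distance are those postulated in \cite[Section 2]{ZZ}. The model with finite Dirichlet boundary values appears in \cite{LRV}, and a hierarchical analogue of the limit is studied in \cite{HZ}.

\subsection{Exact asymptotics and moments for Gaussian multiplicative chaos}\label{sec:gmc}

Taking $\mu=1$ and $t=e^{\gamma c}$ in Theorem~\ref{thm:ZZ} gives the exact effect of an insertion on the small deviations of Gaussian multiplicative chaos (GMC).

\begin{corollary}
For $\gamma\in(0,2]$ and $\alpha<Q$,
\[
\lim_{t\to\infty}t^{\alpha/\gamma}\,\frac{\E\big[\exp(-t\int_\D|x|^{-\gamma\alpha}dM)\big]}{\E[\exp(-tM(\D))]}
=\frac{\Gamma(bQ)\,\Gamma(1+Q/b)}{\Gamma(b(Q-\alpha))\,\Gamma(1+(Q-\alpha)/b)} .
\]
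\end{corollary}

Writing $A_\alpha^{p/2}=L^p(A_\alpha/L^2)^{p/2}$ and using Theorem~\ref{thm:FZZ}(i) and \eqref{eq:FB} below, we get a moment of the critical chaos.

\begin{corollary}
For $\gamma=2$ and $\alpha\in(1,2)$, we have $\E[A_\alpha^{1-\alpha/2}]=\Gamma(\alpha-1)\Gamma(1-\frac\alpha2)/\Gamma(2-\alpha)$.
\end{corollary}

\subsection{Perspectives and outlook}\label{sec:outlook}

Three questions are not settled here. First, for $\alpha\le\gamma/2$ one may hope to recover the meromorphic continuation of \eqref{eq:FZZ} by subtracting divergences from \eqref{eq:U}. Theorem~\ref{thm:FZZ}(ii) identifies only the leading one. Second, \cite{ZZ} proposes a family of solutions indexed by two positive integers. Theorem~\ref{thm:ZZ} shows that large boundary values select the solution $(1,1)$, and says nothing about the others. Third, the general two-point function is predicted in \cite[(6.2)]{ZZ} to be a single conformal block. We verify this when $\gamma<2$ and one insertion is $V_{-b}$; see \eqref{eq:W}.

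\bigskip\noindent\textbf{Organization of the paper.} Section~\ref{sec:pre} contains the background. Theorem~\ref{thm:FZZ} is proved in Section~\ref{sec:FZZ}. We construct the infinite boundary limit in Section~\ref{sec:limit} and compute it in Section~\ref{sec:ZZ}. Both critical results use a convergence statement whose proof is deferred to Section~\ref{sec:crit}.

\section{Preliminaries}\label{sec:pre}

\subsection{Gaussian multiplicative chaos}

We write $N(F)=\int F\,dN$. For $\gamma<2$ let $\hM$ be the chaos of $X$ normalized by $\E[\hM(d^2x)]=d^2x$, so that $M=\varkappa(1-|x|^2)^{2b^2}\hM$. We use the following standard facts for $\gamma<2$; see \cite{RV,DKRV,HRV}.
\begin{enumerate}
\item[(a)] \emph{Girsanov.} $\E\int\Phi(X,x)\hM(d^2x)=\int\E[\Phi(X+\gamma G_x,x)]\,d^2x$ for $\Phi\ge0$.
\item[(b)] The measures $\cA_\phi$ are finite and have no atoms. If $\alpha<Q$ and $B\Subset\D$, then $\int_B|x-z|^{-\gamma\alpha}d\cA_\phi$ has finite moments of every positive order below $\min(\frac4{\gamma^2},\frac2\gamma(Q-\alpha))$.
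\item[(c)] $Z(g)=Z(g\circ\psi+Q\log|\psi'|)$ for every M\"obius map $\psi$ of $\D$.
\item[(d)] \emph{Kahane's inequality.} Let $N_1,N_2$ be the total masses of two Wick-normalized chaoses with the same reference measure, whose covariances satisfy $K_1\le K_2+C$. If $F$ is concave and nondecreasing with $F(0)=0$, then $\E F(N_2)\le C'\,\E F(N_1)$, where $C'$ depends only on $C$.
\item[(e)] \emph{Lattice approximation} (\cite[Section 5]{RV}; see also \cite{Shamov}). Let $\mathsf X$ be the discrete GFF on $\D\cap n^{-1}\mathbb Z^2$ with zero boundary values. It is normalized so that its covariance $\mathsf G$ tends to $G$ locally uniformly off the diagonal. For $w\in C_c(\D)$, the sum $n^{-2}\sum_vw(v)e^{\gamma\mathsf X_v-\gamma^2\mathsf G(v,v)/2}$ converges in law to $\hM(w)$.
\end{enumerate}

For $\gamma<2$, the Fyodorov--Bouchaud formula, proved in \cite{Remy}, states that
\begin{equation}\label{eq:FB}
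\E[L^s]=2^s\,\Gamma(1-sb^2)\qquad\text{for }s<b^{-2}.
\end{equation}
As $\gamma\uparrow2$ with the field fixed, the objects in \eqref{eq:meas} converge in probability to those in \eqref{eq:crit}, the area measure in the vague topology on $\D$; see \cite{APS} and \cite[Section 3]{Powell}. By uniform integrability, \eqref{eq:FB} also holds for $\gamma=2$.

A \emph{background} is a function $g=f+\sum_j\alpha_jG_{z_j}$, where $f$ is bounded and harmonic, the finitely many poles $z_j$ are distinct, and $\alpha_j<Q$. The following statement is proved in Section~\ref{sec:crit}. Superscripts indicate the value of $\gamma$.

\begin{proposition}\label{prop:conv}
Let $g$ be a background with all $\alpha_j<2$, and let $\phi\in\{X,h\}$. Then $\cA^\gamma_\phi(e^{\gamma g})\to\cA^2_\phi(e^{2g})<\infty$ in probability as $\gamma\uparrow2$. Moreover, the moment bound in (b) holds for $\gamma=2$ and $\phi=h$.
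\end{proposition}

In particular $Z(g)\in(0,1]$ for every background and every $\gamma\le2$. Also $Z^\gamma(g)\to Z^2(g)$, and (c) extends to $\gamma=2$.

\subsection{Liouville fields with Dirichlet boundary values}

For a background $g$, a point $z$ that is not a pole of $g$, and $\alpha<Q$, let
\[
u_g(\alpha,z)=\alpha g(z)+\frac{\alpha^2}2\log(1-|z|^2)+\log\frac{Z(g+\alpha G_z)}{Z(g)} .
\]
Then $u_g(0,z)=0$, and \eqref{eq:corr} telescopes:
\begin{equation}\label{eq:tele}
\log\Big\langle\prod_jV_{\alpha_j}(z_j)\Big\rangle_f=\sum_ju_{g_j}(\alpha_j,z_j),\qquad g_j=f+\sum_{k<j}\alpha_kG_{z_k}.
\end{equation}
By (c), the invariance of $G$, and the identity $1-|\psi(z)|^2=|\psi'(z)|(1-|z|^2)$,
\begin{equation}\label{eq:mob}
u_g(\alpha,\psi(z))+2\Delta_\alpha\log|\psi'(z)|=u_{g\circ\psi+Q\log|\psi'|}(\alpha,z).
\end{equation}
For a constant $c$ we abbreviate $u_c(\alpha)=u_c(\alpha,0)$.

\section{Proof of the FZZ formula on the full range}\label{sec:FZZ}

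\begin{proof}[Proof of Theorem~\ref{thm:FZZ}]
(i) For $\gamma<2$ this is \cite[Theorem 1.2]{ARS}, transported to the disk. The scale there is $1/(4\sin\pi b^2)$, and the prefactors in \eqref{eq:meas} multiply $A_\alpha/L^2$ by $\sin\pi b^2$. Now fix $\alpha\in(1,2)$ and let $\gamma\uparrow2$, so that $p\to2-\alpha<1$. By Proposition~\ref{prop:conv}, $(A_\alpha,L)$ converges in probability to its critical version, and the critical $L$ is positive by \eqref{eq:FB}. Also by \eqref{eq:FB}, $L^p$ is uniformly integrable. Hence $\E[L^pF(A_\alpha/L^2)]$ converges for each bounded continuous $F$, which gives (i) at $\gamma=2$.

(ii) Put $t=4/\gamma^2\ge1$. Since $p\ge t$, and $\E[L^s]\to\infty$ as $s\uparrow t$ by \eqref{eq:FB}, we have $\E[L^p]=\infty$. For $s\in[\frac34t,t)$ let $\alpha_s=Q-bs>\frac\gamma2$. By (i), $A_{\alpha_s}/L^2$ has law $\IG(s)$ under $\P_s$. Fix $r<1$ and let $B_r=\int_{|x|<r}|x|^{-\gamma\alpha_{3t/4}}d\cA_h$. Then
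\begin{equation}\label{eq:sand0}
r^{\gamma(\alpha_s-\alpha)}(A_{\alpha_s}-B_r)\le A_\alpha\le A_{\alpha_s}.
\end{equation}
By H\"older's inequality with exponents $\frac{2t}{2t-1}$ and $2t$,
\[
\E\big[L^s(1\wedge B_r/L^2)\big]\le\E\big[L^{s-2/3}B_r^{1/3}\big]
\le\E\Big[L^{t\frac{s-2/3}{t-1/2}}\Big]^{1-\frac1{2t}}\,\E\big[B_r^{2t/3}\big]^{\frac1{2t}} .
\]
The right side stays bounded as $s\uparrow t$, by \eqref{eq:FB} and by (b) or Proposition~\ref{prop:conv}. Dividing by $\E[L^s]$ shows that $B_r/L^2\to0$ in $\P_s$-probability. It remains to let $s\uparrow t$ and then $r\uparrow1$ in \eqref{eq:sand0}.

(iii) Here $p\in(0,1)$. Let $T$ have law $\IG(p)$. By (i), \eqref{eq:FB} and the substitution $\ell=e^{bc}L$,
\begin{equation}\label{eq:ell}
U(\alpha)=\frac{2^p\Gamma(1-pb^2)}{b}\int_0^\infty\ell^{-p-1}\,\E\big[e^{-\mu\ell^2T-\mu_B\ell}-1\big]\,d\ell .
\end{equation}
We have $\E[e^{-\mu\ell^2T}]=\frac2{\Gamma(p)}(\sqrt\mu\ell/2)^pK_p(\sqrt\mu\ell)$, where $K_p$ is the modified Bessel function. This is $1-O(\ell^{2p})$ as $\ell\to0$, and is of order $\ell^{p-1/2}e^{-\sqrt\mu\ell}$ as $\ell\to\infty$. So the integral converges absolutely exactly when $\operatorname{Re}\mu_B\ge-\sqrt\mu$. It is continuous on this half-plane and analytic inside it.

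The integral in \eqref{eq:ell} depends on $(\gamma,\alpha)$ only through $p$. For $\mu_B>0$, \cite[Theorem 1.1]{ARS}, applied with any $\gamma<2$, evaluates it as $2^{1-p}\mu^{p/2}\Gamma(-p)\cos(p\theta)$. Analytic continuation in $\mu_B$ completes the proof.
\end{proof}

\section{Correlation inequalities and the infinite boundary limit}\label{sec:limit}

\subsection{A comparison principle}

\begin{proposition}\label{prop:comp}
Let $\gamma\in(0,2]$, and let $g\le g'$ be backgrounds with no pole at $z$. On $(-\infty,Q)$, the function $\alpha\mapsto u_{g'}(\alpha,z)-u_g(\alpha,z)$ is nondecreasing and Lipschitz with constant $g'(z)-g(z)$. The function $\alpha\mapsto u_g(\alpha,z)$ is concave.
\end{proposition}

In particular, $u_g(\alpha,z)$ increases with $g$ when $\alpha\ge0$ and decreases with $g$ when $\alpha\le0$.

\begin{proof}
By Proposition~\ref{prop:conv} we may assume $\gamma<2$. We start on the lattice of (e). Let $V(\mathsf X)=\sum_v\mathsf m_ve^{\gamma\mathsf X_v}$ with $\mathsf m_v\ge0$. For a vector $\mathsf a$, the Cameron--Martin formula gives
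\[
\Phi(\mathsf a):=\log\E\big[e^{-V(\mathsf X+\mathsf G\mathsf a)}\big]=\log\E\big[e^{\mathsf a\cdot\mathsf X-V(\mathsf X)}\big]-\tfrac12\,\mathsf a\cdot\mathsf G\mathsf a .
\]
The Hessian of $\Phi$ is $\Cov-\mathsf G$, where $\Cov$ is the covariance matrix of $\mathsf X$ under the measure tilted by $e^{\mathsf a\cdot\mathsf X-V}$. This measure satisfies the FKG inequality, because $\mathsf G^{-1}$ has nonpositive off-diagonal entries and $V$ is a sum of one-site terms. Hence $\Cov(\mathsf X_u,\mathsf X_v)\ge0$. Gaussian integration by parts and FKG also give
\[
\Cov(\mathsf X_u,\mathsf X_v)=\mathsf G(u,v)-\gamma\sum_y\mathsf G(v,y)\,\mathsf m_y\Cov(\mathsf X_u,e^{\gamma\mathsf X_y})\le\mathsf G(u,v),
\]
a bound familiar from \cite{HS}. Integrating the Hessian, we get for $\mathsf a,\mathsf a'\ge0$
\begin{equation}\label{eq:disc}
-\mathsf a\cdot\mathsf G\mathsf a'\le\Phi(\mathsf a+\mathsf a')+\Phi(0)-\Phi(\mathsf a)-\Phi(\mathsf a')\le0 .
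\end{equation}
Moreover $\Phi$ is concave by Pr\'ekopa's theorem \cite{Prekopa}, since $V(\mathsf X+\mathsf G\mathsf a)$ is jointly convex in $(\mathsf X,\mathsf a)$.

Let $Z_w(s)=\E[e^{-M(we^{\gamma s})}]$ for $0\le w\in C_c(\D)$. Take $s=aG_z$ and $t=\sum_ja_jG_{y_j}$, with $a,a_j\ge0$, $y_j\ne z$, and all poles off the support of $w$. By (e), inequality \eqref{eq:disc} passes to the limit as
\begin{equation}\label{eq:cont}
e^{-at(z)}\le\frac{Z_w(s+t)\,Z_w(0)}{Z_w(s)\,Z_w(t)}\le1 .
\end{equation}
For $|\xi|=1$, the function $G_{r\xi}/(1-r)$ tends to the Poisson kernel as $r\uparrow1$. So a nonnegative bounded harmonic function is a locally uniform limit of positive combinations of $G_y$ with $|y|\to1$, and \eqref{eq:cont} remains true when such a function is added to $t$. By the minimum principle, $t=g'-g$ is of this form.

Given $\alpha<\alpha'<Q$, take $a=\alpha'-\alpha$ and let $w$ increase to $\mu e^{\gamma(g+\alpha G_z)}$ off the poles. Then \eqref{eq:cont} becomes
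\[
0\le[u_{g'}(\alpha',z)-u_g(\alpha',z)]-[u_{g'}(\alpha,z)-u_g(\alpha,z)]\le a\,t(z).
\]
The same limits show that $\log Z(g+\alpha G_z)$ is concave in $\alpha$, and hence so is $u_g(\alpha,z)$.
\end{proof}

Let $d(z)=\log\frac{1+|z|}{1-|z|}$. A M\"obius map $\psi$ with $\psi(0)=z$ satisfies $|\log|\psi'||\le d(z)$ on $\D$. So by \eqref{eq:mob} and Proposition~\ref{prop:comp},
\begin{equation}\label{eq:sand}
u_c(\alpha,z)+2\Delta_\alpha\log(1-|z|^2)\ \text{ lies between }\ u_{c-Qd(z)}(\alpha)\ \text{ and }\ u_{c+Qd(z)}(\alpha).
\end{equation}

\subsection{Bounds that are uniform in the boundary values}

Assume $\gamma<2$, so that $\gamma<Q$. Define
\[
P_g(x)=\varkappa\mu\,e^{u_g(\gamma,x)},\qquad \Pi(x)=\frac{2Q}{\pi\gamma}\,\frac1{(1-|x|^2)^2},\qquad \omega_c=\frac{P_c(0)}{\Pi(0)} .
\]
By (a), $P_g$ is the mean density of $\mu e^{\gamma g}M$ under the interacting measure. For $\alpha<2/\gamma$ we may differentiate under the expectation, and (a) gives the equation of motion
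\begin{equation}\label{eq:eom}
\partial_\alpha u_c(\alpha,z)=c+\alpha\log(1-|z|^2)-\gamma\int_\D G(z,x)P_{c+\alpha G_z}(x)\,d^2x .
\end{equation}
Let $m_c(z)=\partial_\alpha u_c(0,z)$ and $m_c=m_c(0)$. By Proposition~\ref{prop:comp}, $\omega_c$ and $m_c$ are nondecreasing in $c$, and $m_c$ is $1$-Lipschitz. Since $\Delta_\gamma=1$, \eqref{eq:sand} gives
\begin{equation}\label{eq:sandP}
\omega_{c-Qd(x)}\Pi(x)\le P_c(x)\le\omega_{c+Qd(x)}\Pi(x).
\end{equation}

\begin{lemma}\label{lem:apriori}
Let $\gamma<2$. As $c\to\infty$, $m_c$ has a finite limit $m_\infty$, and $u_c(\alpha)$ has a finite limit $u_\infty(\alpha)$ for each $\alpha<Q$. Moreover $\omega_c\uparrow1$, and
\begin{equation}\label{eq:rate}
1-\omega_{2c}\le\frac{m_\infty-m_0}{c-2Q\log2}\qquad\text{for }c>2Q\log2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $|z|=r$, $R=d(z)$, and $\lambda_R=-Q\log(1-r^2)=2Q\log\cosh\frac R2$. Averaging \eqref{eq:eom} at $\alpha=0$ over the circle of radius $r$ gives
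\[
m_c(z)-m_c=\gamma\int_{|x|<r}\log\frac r{|x|}\,P_c(x)\,d^2x .
\]
With $\Pi$ in place of $P_c$, the right side equals $\lambda_R$. Differentiating \eqref{eq:sand} at $\alpha=0$ gives $m_{c-QR}\le m_c(z)-\lambda_R\le m_{c+QR}$. Together with \eqref{eq:sandP}, this yields
\begin{equation}\label{eq:flux}
(\omega_{c-QR}-1)\lambda_R\le m_{c+QR}-m_c,\qquad (1-\omega_{c+QR})\lambda_R\le m_c-m_{c-QR}.
\end{equation}
The first inequality with $R=1$ shows that $\omega_\infty:=\sup_c\omega_c<\infty$. Hence $P_c\le\omega_\infty\Pi$.

By Proposition~\ref{prop:comp}, the ratio $P_{c+\alpha G_0}(x)/P_c(x)$ lies between $1$ and $|x|^{-\gamma\alpha}$. So \eqref{eq:eom} gives, for $\alpha<2/\gamma$,
\begin{equation}\label{eq:J}
|\partial_\alpha u_c(\alpha)-m_c|\le\omega_\infty\gamma\int_\D\log\frac1{|x|}\;\big||x|^{-\gamma\alpha}-1\big|\;\Pi(x)\,d^2x .
\end{equation}
The integral is finite, because the first two factors each vanish linearly at $\partial\D$. It is locally bounded in $\alpha$ and does not depend on $c$.

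Take $\alpha_0=\gamma/4$, which is smaller than both $\gamma$ and $2/\gamma$. For $c\ge0$, \eqref{eq:J} and Proposition~\ref{prop:comp} give
\[
\alpha_0m_c-C\le u_c(\alpha_0)\le u_0(\alpha_0)+u_c(\gamma)-u_0(\gamma)\le u_0(\alpha_0)+\log(\omega_\infty/\omega_0).
\]
Thus $m_\infty<\infty$. Letting $c\to\infty$ in \eqref{eq:flux} now shows that $\omega_\infty=1$. The second inequality in \eqref{eq:flux} with $R=c/Q$ gives \eqref{eq:rate}, since $\lambda_R\ge QR-2Q\log2$.

Finally, $u_c(\alpha)$ is monotone in $c$. For $\alpha\ge0$ it increases, and it is at most $\alpha m_\infty$ by concavity. For $\alpha<0$ it decreases, and it is bounded below by \eqref{eq:J}.
\end{proof}

\begin{proposition}\label{prop:exist}
Let $\gamma\in(0,2]$, and suppose that $u_c(\alpha)$ has a finite limit $u_\infty(\alpha)$ for every $\alpha<Q$. Then the limits in Theorem~\ref{thm:ZZ} exist in $(0,\infty)$, do not depend on $(f_n)$, and are M\"obius covariant. Moreover $\langle V_\alpha(z)\rangle_\ZZ=e^{u_\infty(\alpha)}(1-|z|^2)^{-2\Delta_\alpha}$, and
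\begin{equation}\label{eq:cluster}
\Big|\log\frac{\langle V_\alpha(y)V_\beta(z)\rangle_\ZZ}{\langle V_\alpha(y)\rangle_\ZZ\langle V_\beta(z)\rangle_\ZZ}\Big|\le|\alpha\beta|\,G(y,z).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:sand}, $u_c(\alpha,z)\to u_\infty(\alpha)-2\Delta_\alpha\log(1-|z|^2)$. Let $g_0=\sum_k\beta_kG_{y_k}$ be a background with no pole at $z$. Applying Proposition~\ref{prop:comp} to one pole at a time gives
\[
|u_{c+g_0}(\alpha,z)-u_c(\alpha,z)|\le|\alpha|\sum_k|\beta_k|\,G(y_k,z).
\]
So $u_{c+g_0}(\alpha,z)$ is monotone and bounded as $c\to\infty$, and it converges. The quantity $u_{f_n+g_0}(\alpha,z)$ lies between the values at $c=\inf f_n$ and $c=\sup f_n$, so it has the same limit. Convergence and \eqref{eq:cluster} now follow from \eqref{eq:tele}. Covariance follows from \eqref{eq:mob}, because $f_n\circ\psi+Q\log|\psi'|$ is again an admissible sequence.
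\end{proof}

\section{Proof of the ZZ formula}\label{sec:ZZ}

In Sections~\ref{sec:bpz} and~\ref{sec:shift} we fix $\gamma<2$ and $\alpha<Q$, and set $\tau=b(Q-\alpha)>0$. Write $\eta=|z|^2$ and $D=\eta\,\frac d{d\eta}$. By rotation invariance we may define
\[
W_c(\eta)=e^{(\alpha-b)c}\,\frac{Z(c+\alpha G_0-bG_z)}{Z(c)},\qquad\text{so that}\qquad
\langle V_\alpha(0)V_{-b}(z)\rangle_c=\eta^{\alpha b/2}(1-\eta)^{b^2/2}\,W_c(\eta).
\]
By dominated convergence, $W_c$ is continuous on $[0,1)$, and $W_c(0)=e^{u_c(\alpha-b)}$.

\subsection{An approximate BPZ equation}\label{sec:bpz}

\begin{proposition}\label{prop:bpz}
The function $W_c$ has a locally Lipschitz derivative on $(0,1)$. Almost everywhere,
\[
\Big|D^2W_c-\tau DW_c-\frac{b^3Q\,\eta}{(1-\eta)^2}W_c\Big|\le\frac{b^2Q\sqrt\eta}{(1-\sqrt\eta)^2}\;e_c(\eta)\,W_c,
\]
where $e_c(\eta)=|\partial_cu_c(\alpha)|+|\partial_cu_{c+\alpha G_0}(-b,z)|\le|\alpha|+b$.
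\end{proposition}

Fix $c$ and $0<|z|<1$. Let $Y=Z(c+\alpha G_0-bG_z)$. Then $Y=\E[e^{-N(1)}]$, where $N=\rho\hM$ and
\[
\rho(x)=\varkappa\mu e^{\gamma c}\,(1-|x|^2)^{2b^2}\,|x|^{-2b\alpha}\,\Big|\frac{x-z}{1-x\bar z}\Big|^{2b^2}.
\]
Write $\E^*[\,\cdot\,]=\E[\,\cdot\;e^{-N(1)}]$. Introduce the functions
\[
k=\frac z{z-x},\qquad k_*=\frac{z\bar x}{z\bar x-1},\qquad \sigma=k-k_*,\qquad
\zeta=k_*^2-k_*=\frac{z\bar x}{(1-z\bar x)^2},
\]
and the complex vector field $v=k\,x\partial_x-k_*\,\bar x\partial_{\bar x}$. It vanishes at $0$ and is tangent to $\partial\D$. Direct differentiation gives
\begin{equation}\label{eq:alg}
\begin{aligned}
&z\partial_z\log\rho=b^2\sigma,&& z\partial_z\sigma=\sigma-k^2+k_*^2,\\
&\dv v=k^2+k_*^2-2k_*,&& v\log|x|^2=\sigma,\\
&v\log(1-|x|^2)=kk_*-k_*,\qquad&& vG_z=-\tfrac12\big(z\partial_z\sigma+\tfrac{\eta}{\eta-1}(\bar\sigma-\sigma)\big).
\end{aligned}
\end{equation}
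We also have
\begin{equation}\label{eq:K}
(v_x+v_y)G(x,y)=-\tfrac12\sigma(x)\sigma(y).
\end{equation}
To check \eqref{eq:K}, put $x_*=1/\bar x$. Then $v=\xi(x)\partial_x+\xi(x_*)\partial_{x_*}$ with $\xi(x)=xk(x)$, and $k_*(x)=k(x_*)$. Now use $G(x,y)=\frac12\log\frac{(x-y_*)(x_*-y)}{(x-y)(x_*-y_*)}$ and $\frac{\xi(x)-\xi(y)}{x-y}=k(x)k(y)$.

The estimates below involve the random variable $\Xi=1+\hM(|x-z|^{2b^2-2})$. Its mean is bounded uniformly in $z$.

\begin{lemma}\label{lem:ward}
$\E^*\big[N\big(\rho^{-1}\dv(\rho v)\big)\big]=-b^2\,\E^*\big[N(\sigma)^2\big]$.
\end{lemma}

\begin{proof}
We first show that every smooth $w\ge0$ with compact support in $\D\setminus\{z\}$ satisfies
\begin{equation}\label{eq:ward}
\E\big[e^{-\hM(w)}\hM(\dv(wv))\big]=-b^2\,\E\big[e^{-\hM(w)}\hM(w\sigma)^2\big].
\end{equation}
Convolve $X$ with a smooth radial mollifier at scale $\eps$, and let $G^\eps$ and $\hM_\eps$ be the resulting covariance and chaos. By Girsanov's theorem, the regularized left side equals $\int\dv(wv)H\,d^2x$, where $H(x)=\E\exp(-\hM_\eps(we^{\gamma^2G^\eps(x,\cdot)}))$. Integrating by parts and symmetrizing turns this into
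\[
\frac{\gamma^2}2\,\E\Big[e^{-\hM_\eps(w)}\iint(v_x+v_y)G^\eps(x,y)\,w(x)w(y)\,\hM_\eps(d^2x)\hM_\eps(d^2y)\Big].
\]
On the support of $w$ the vector field $v$ is Lipschitz, so the kernel is bounded uniformly in $\eps$. It equals \eqref{eq:K} when $|x-y|>2\eps$. Since $\hM$ has no atoms and $t^2e^{-t}$ is bounded, the expression converges to the right side of \eqref{eq:ward}. The left side converges because $\hM_\eps(\dv(wv))$ converges in $L^1$.

Now let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Apply \eqref{eq:ward} to
\[
w_\delta=\chi\Big(\frac{|x-z|}\delta\Big)\,\chi\Big(\frac{1-|x|^2}\delta\Big)\Big(1+\frac{\delta^2}{|x|^2}\Big)^{-b\alpha}\rho .
\]
By \eqref{eq:alg}, $v\log(|x|^2+\delta^2)$ is uniformly bounded near $0$, and $v\log(1-|x|^2)$ is bounded near $\partial\D$. Hence, uniformly for small $\delta$,
\[
|\dv(w_\delta v)|+w_\delta|\sigma|^2\le Cw_\delta+C|x-z|^{2b^2-2}\le C'\rho+C'|x-z|^{2b^2-2}.
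\]
So all the integrals against $\hM$ converge almost surely as $\delta\to0$. Since $|\hM(w_\delta\sigma)|^2\le\hM(w_\delta)\hM(w_\delta|\sigma|^2)$, both random variables in \eqref{eq:ward} are bounded by $C\Xi$. The lemma follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bpz}]
On radial functions, $z\partial_z=\bar z\partial_{\bar z}=D$. We claim that, as distributions,
\begin{equation}\label{eq:DY}
DY=-b^2\E^*[N(\sigma)]=-b^2\E^*[N(\bar\sigma)],\qquad
D^2Y=\E^*\big[b^4N(\sigma)^2-N(b^4\sigma^2+b^2z\partial_z\sigma)\big].
\end{equation}
Indeed, replace $|x-z|^{2b^2}$ in $\rho$ by $(|x-z|^2+\delta^2)^{b^2}$ and differentiate under the expectation. As in Lemma~\ref{lem:ward}, every term is bounded by $C\Xi$, uniformly in $\delta$ and locally uniformly in $z$. So we may let $\delta\to0$. The right sides of \eqref{eq:DY} are locally bounded, which gives the stated regularity.

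By Lemma~\ref{lem:ward}, $D^2Y=-b^2\E^*[N(E)]$, where $E=\dv v+v\log\rho+b^2\sigma^2+z\partial_z\sigma$. Using \eqref{eq:alg} and $bQ=1+b^2$,
\begin{align*}
E&=k^2+k_*^2-2k_*+2b^2(kk_*-k_*)-b\alpha\sigma+(1+b^2)\,z\partial_z\sigma+b^2\sigma^2+\tfrac{b^2\eta}{\eta-1}(\bar\sigma-\sigma)\\
&=2bQ\,\zeta+\tau\sigma+\tfrac{b^2\eta}{\eta-1}(\bar\sigma-\sigma).
\end{align*}
The last term contributes nothing, by \eqref{eq:DY}.

The function $\zeta$ is bounded and harmonic in $x$. Let $\delta_\zeta$ be the derivative with respect to the boundary values, taken at $f=c$ in the direction $\zeta$, and extended to complex directions by linearity. Then $\delta_\zeta Y=-2b\,\E^*[N(\zeta)]$, and we obtain the exact identity
\begin{equation}\label{eq:exact}
D^2Y-\tau DY=b^2Q\,\delta_\zeta Y .
\end{equation}

Let $F_f=\langle V_\alpha(0)V_{-b}(z)\rangle_f$. We have $\zeta(0)=0$ and $\zeta(z)=\eta/(1-\eta)^2$. Also $\delta_\zeta Z(c)=0$, because $P_c$ is radial and $\zeta$ has mean zero on circles centered at $0$. So \eqref{eq:corr} gives
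\[
\frac{\delta_\zeta Y}{Y}=\frac{b\eta}{(1-\eta)^2}+\delta_\zeta\log F .
\]
By \eqref{eq:tele}, $\log F_f=u_f(\alpha,0)+u_{f+\alpha G_0}(-b,z)$. Each of the two terms is monotone in $f$ by Proposition~\ref{prop:comp}. Its derivative is therefore a linear functional of constant sign, whose norm is the absolute value of its derivative in $c$. Hence
\[
|\delta_\zeta\log F|\le\|\zeta\|_\infty\,e_c(\eta),\qquad \|\zeta\|_\infty=\frac{\sqrt\eta}{(1-\sqrt\eta)^2}.
\]
Inserting this in \eqref{eq:exact} proves the inequality. The bound on $e_c$ follows from the Lipschitz bound in Proposition~\ref{prop:comp}.
\end{proof}

\subsection{From the BPZ equation to the ZZ formula}\label{sec:shift}

\begin{proposition}\label{prop:shift}
For $\gamma<2$ and $\alpha<Q$,
\[
e^{u_\infty(\alpha-b)}=e^{u_\infty(\alpha)+u_\infty(-b)}\,\frac{\Gamma(2+2b^2)\,\Gamma(\tau)}{\Gamma(1+b^2)\,\Gamma(\tau+1+b^2)} .
\]
\end{proposition}

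\begin{proof}
By Lemma~\ref{lem:apriori} and Proposition~\ref{prop:exist}, $W_c$ converges pointwise on $(0,1)$ to a function $W$. Since $u_{c+\alpha G_0}(-b,z)$ decreases in $c$, for $c\ge0$ we have
\[
W_c\le e^{u_c(\alpha)-u_0(\alpha)}\,W_0\le C\qquad\text{on }[0,1).
\]
The two functions of $c$ differentiated in $e_c(\eta)$ are monotone and convergent. So $\int_n^{n+1}e_c(\eta)\,dc\to0$ boundedly as $n\to\infty$. We pair the inequality of Proposition~\ref{prop:bpz} with a test function, integrate over $c\in[n,n+1]$, and let $n\to\infty$. This gives
\[
D^2W-\tau DW=\frac{b^2(1+b^2)\,\eta}{(1-\eta)^2}\,W
\]
in the sense of distributions. Hence $W$ agrees almost everywhere with a classical solution. It does so everywhere, because the $W_c$ are bounded with locally bounded $D^2W_c-\tau DW_c$, and thus locally equicontinuous.

This equation is hypergeometric, with exponents $1+b^2$ and $-b^2$ at $\eta=1$. By \eqref{eq:cluster} and the identity $-2\Delta_{-b}=1+\frac32b^2$, we have $W(\eta)\sim e^{u_\infty(\alpha)+u_\infty(-b)}(1-\eta)^{1+b^2}$ as $\eta\to1$. Therefore
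\begin{equation}\label{eq:W}
W(\eta)=e^{u_\infty(\alpha)+u_\infty(-b)}\,(1-\eta)^{1+b^2}\,{}_2F_1\big(1+b^2,\,b\alpha;\,2+2b^2;\,1-\eta\big).
\end{equation}
By Gauss's summation formula, which applies because $\tau>0$, the right side in the proposition equals $W(0+)$.

It remains to show that $W(0+)=\lim_{c\to\infty}W_c(0)$. Let $y=W_c-W_c(0)$. By Proposition~\ref{prop:bpz}, $|D(Dy-\tau y)|\le C\sqrt\eta$ on $(0,\frac14]$, uniformly in $c\ge0$. So $Dy-\tau y$ has a limit at $0$. This limit is $0$, since otherwise $y$ would diverge logarithmically. Thus $|D(\eta^{-\tau}y)|\le C\eta^{1/2-\tau}$. Integrating from $\eta$ to $\frac14$ gives $|y(\eta)|\le C\eta^{\tau\wedge1/2}\log\frac1\eta$, uniformly in $c\ge0$. So the two limits may be exchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ZZ} for $\gamma<2$]
By Lemma~\ref{lem:apriori} and Proposition~\ref{prop:exist}, it suffices to show that $\varphi:=u_\infty-\log U_\ZZ$ vanishes. From \eqref{eq:ZZ},
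\[
\frac{U_\ZZ(\alpha-b)}{U_\ZZ(\alpha)}=b^2\sqrt\mu\;\frac{\Gamma(\tau)}{\Gamma(\tau+1+b^2)} .
\]
So Proposition~\ref{prop:shift} shows that $\varphi$ is the sum of a linear function and a $b$-periodic function. In particular, the second differences of $\varphi$ are $b$-periodic.

The function $u_\infty$ is concave by Proposition~\ref{prop:comp}, and $(\log U_\ZZ)''(\alpha)\to0$ as $\alpha\to-\infty$. Translating by $-nb$ and letting $n\to\infty$, we see that all second differences of $\varphi$ are nonpositive. The periodic part is thus continuous and concave, hence constant. So $\varphi$ is affine.

Clearly $\varphi(0)=0$. Since $\omega_c\to1$, we have $\varkappa\mu e^{u_\infty(\gamma)}=\frac{2Q}{\pi\gamma}$. On the other hand,
\[
\varkappa\mu\,U_\ZZ(\gamma)=\frac{\Gamma(1-b^2)}{\pi\Gamma(b^2)}\cdot\frac{\Gamma(1+b^2)\Gamma(2+b^{-2})}{\Gamma(1-b^2)\Gamma(b^{-2})}=\frac{1+b^{-2}}\pi=\frac{2Q}{\pi\gamma}.
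\]
Hence $\varphi(\gamma)=0$, and $\varphi\equiv0$.
\end{proof}

\subsection{The critical coupling}

\begin{proof}[Proof of Theorem~\ref{thm:ZZ} for $\gamma=2$]
Fix $\alpha<2$ and let $\gamma\uparrow2$. Then $u^\gamma_c(\alpha)\to u^2_c(\alpha)$ by Proposition~\ref{prop:conv}, and $U^\gamma_\ZZ(\alpha)\to U^2_\ZZ(\alpha)$. By Proposition~\ref{prop:exist}, it suffices to prove that $u^\gamma_c(\alpha)\to u^\gamma_\infty(\alpha)$ as $c\to\infty$, uniformly for $\gamma<2$ close to $2$. Below, $C$ does not depend on such $\gamma$.

Derivatives of concave functions converge wherever the limit is differentiable, so $m_\infty=(\log U_\ZZ)'(0)\le C$. Concavity also gives $m_0\ge u_0(1)\ge-C$. Thus \eqref{eq:rate} yields $1-\omega_c\le C/c$ for $c\ge C$. By Proposition~\ref{prop:comp},
\[
0\le u_\infty(\alpha)-u_c(\alpha)\le-\log\omega_c\le C/c\qquad\text{for }0\le\alpha\le\gamma .
\]
This settles the case $\alpha\in[0,2)$. Taking $\alpha=c^{-1/2}$ and using $m_c\ge u_c(\alpha)/\alpha$, we also get $m_\infty-m_c\le Cc^{-1/2}$.

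Now let $\alpha<0$ and $c'>c$. By \eqref{eq:eom},
\[
\partial_\alpha u_{c'}(\alpha)-\partial_\alpha u_c(\alpha)=m_{c'}-m_c+\gamma\int_\D G_0\big[(P_{c'}-P_{c'+\alpha G_0})-(P_c-P_{c+\alpha G_0})\big]\,d^2x .
\]
Since $P_{c'+\alpha G_0}\ge P_{c+\alpha G_0}$, the bracket is at most $P_{c'}-P_c$. Since $P_c\ge P_{c+\alpha G_0}$, it is also at most $P_{c'}-P_{c'+\alpha G_0}$. By \eqref{eq:sandP} and Proposition~\ref{prop:comp}, it is therefore at most
\[
\Pi(x)\min\big\{1-\omega_{c-Qd(x)},\;1-|x|^{2|\alpha|}\big\}.
\]
By dominated convergence, the integral of this bound against $G_0$ tends to $0$ as $c\to\infty$. The convergence is uniform in $\gamma$ and for $\alpha$ in bounded sets. Integrating over $[\alpha,0]$ and letting $c'\to\infty$ gives $0\le u_c(\alpha)-u_\infty(\alpha)\le o(1)$, uniformly in $\gamma$.
\end{proof}

\section{Proof of the convergence of the total area}\label{sec:crit}

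We now prove Proposition~\ref{prop:conv}. Throughout, $b^2\in[\frac23,1)$, and constants do not depend on $b$.

For $\mathsf k\in\{2,4\}$ put $\beta=b\sqrt{2\log\mathsf k}$. Attach independent Brownian paths of duration $1$ to the edges of the rooted $\mathsf k$-ary tree. For a vertex $I$ of generation $|I|=n$, let $B_I$ be the concatenation of the paths from the root to $I$. Set
\[
w_I(t)=\mathsf k^{-t}e^{\beta B_I(t)-\beta^2t/2},\qquad w_I=w_I(n),\qquad \xi=\lim_{n\to\infty}\sum_{|I|=n}w_I .
\]
For $a>0$, let $E_a$ be the event that $w_I(t)\le e^a$ for all $I$ and $t$.

\begin{lemma}\label{lem:tree}
We have $\P(E_a^c)\le\mathsf ke^{-a}$ and $\E[(\varkappa\xi)^q]\le C_q$ for $q\in(0,1)$. Moreover,
\[
\E\Big[1_{E_a}\sum_{|I|=n}w_I^{3/2}\Big]\le C_an^{-3/2}.
\]
\end{lemma}

\begin{proof}
The process $\sum_{|I|=\lceil t\rceil}\mathsf k^{t-\lceil t\rceil}w_I(t)$ is a nonnegative martingale of mean $1$. The first bound follows from Doob's inequality.

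By Girsanov's theorem, $\E\sum_{|I|=n}w_I\Phi(-\log w_I(\cdot))=\E\,\Phi(S|_{[0,n]})$, where $S$ is a Brownian motion with variance $\beta^2$ and drift $(1-b^2)\log\mathsf k$. By Fatou's lemma,
\[
\E[\xi1_{E_a}]\le\P(\inf S\ge-a)=1-e^{-a(1-b^2)/b^2}\le Ca/\varkappa .
\]
Taking $a=\log t$ gives $\P(\varkappa\xi>t)\le Ct^{-1}\log t$ for $t\ge2$, which implies the second bound.

The last expectation is at most $\E[e^{-S_n/2};\min_{[0,n]}S\ge-a]$. On this event, the density of $S_n$ at $y\ge-a$ is at most $Ca(y+a)n^{-3/2}e^{y(1-b^2)/(2b^2)}$, by the reflection principle. Since $(1-b^2)/(2b^2)\le\frac14$, the third bound follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conv}]
Let $S_\delta$ be the $\delta$-neighborhood in $\D$ of the union of $\partial\D$ and the poles of $g$. In view of the vague convergence, it suffices to show that
\begin{equation}\label{eq:tight}
\lim_{\delta\to0}\sup_\gamma\E\Big[1\wedge\int_{S_\delta}e^{\gamma g}\,d\cA^\gamma_\phi\Big]=0 .
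\end{equation}
Indeed, the same bound then holds at $\gamma=2$ by Fatou's lemma.

We may write $h=X+\mathfrak h$ with $\mathfrak h$ an independent centered Gaussian harmonic function. Since $\cosh(\gamma\mathfrak h)\ge1$, we have $2\cA_X\le\cA_{X+\mathfrak h}+\cA_{X-\mathfrak h}$. Both fields on the right have the law of $h$, so we may take $\phi=h$. The measure $\cA_h$ is the Wick-normalized chaos of $h$ with reference measure $\varkappa(1-|x|^2)^{-2b^2}d^2x$.

\emph{Near the poles.} Let $\square$ be a square of side $2^{-n}$ in a fixed compact subset of $\D$. If two points lie in a common dyadic subsquare of $\square$ of generation $j$, their covariance is at least $(n+j)\log2-C$. We compare, by (d), with the sum of a Gaussian variable of variance $n\log2$ and an independent hierarchical field on the $4$-ary tree. Lemma~\ref{lem:tree} gives
\[
\E[\cA_h(\square)^q]\le C_q\,2^{-nq\gamma(Q-qb)}\qquad\text{for }q\in(0,1).
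\]
Let $z$ be a pole with coefficient $\alpha<2$, and let $\alpha^+=\max(\alpha,0)$. Take $q<\min(1,2-\alpha^+)$, so that $Q-\alpha^+-qb\ge2-\alpha^+-q>0$. Summing over concentric squares and using subadditivity gives
\[
\E\Big[\Big(\int_{|x-z|<\delta}|x-z|^{-\gamma\alpha}d\cA_h\Big)^q\Big]\le C\delta^{q(2-\alpha^+-q)} .
\]
This handles the poles in \eqref{eq:tight}. With Fatou's lemma, these two estimates also give the moment bound at $\gamma=2$.

\emph{Near the boundary.} Here $e^{\gamma g}$ is bounded. Identify the dyadic arcs $I\subset\partial\D$ with the vertices of the binary tree. For $|I|=n\ge1$ let
\[
\square_I=\{r\xi':\ \xi'\in I,\ 2^{-n-1}\le1-r<2^{-n}\}.
\]
Subdivide each $\square_I$ repeatedly into four polar rectangles of equal area. Define a comparison field on $\square_I$ as $\sqrt{2\log2}\,B_I(n)$ plus an independent hierarchical field on this subdivision, with variance $\log2$ per generation.

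If $x\in\square_I$ and $y\in\square_J$, and the last common ancestor of $I$ and $J$ has generation $m$, then $|x-y|$ and $|1-x\bar y|$ are at most $C2^{-m}$. If $x,y\in\square_I$ share a rectangle of generation $j$, then $|x-y|\le C2^{-n-j}$. So the covariance of the comparison field is at most that of $h$ plus a constant. Its chaos gives $\square_I$ a mass at most
\[
C\varkappa\,2^{(2b^2-2)n}\,e^{\gamma\sqrt{2\log2}\,B_I(n)-4b^2n\log2}\,\xi_I=C\,w_I^2\,\varkappa\xi_I .
\]
Here the $w_I$ belong to the binary tree, and the $\xi_I$ are copies of the $4$-ary variable $\xi$, independent of the $w_I$. By (d), the inequality $1\wedge t\le t^{3/4}$, and Lemma~\ref{lem:tree},
\[
\E\big[1\wedge\cA_h(\{|x|>1-2^{-n_0}\})\big]\le C\,\P(E_a^c)+C\sum_{n\ge n_0}\E\Big[1_{E_a}\sum_{|I|=n}w_I^{3/2}\Big]\le Ce^{-a}+C_an_0^{-1/2}.
\]
Letting $n_0\to\infty$ and then $a\to\infty$ proves \eqref{eq:tight}.
\end{proof}

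\end{document}
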